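\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Wave operators for electromagnetic potentials]{$L^p$ bounds for the wave operators\\ of critical electromagnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wave operators of $H=(-i\nabla-A)^2+V$ on $\R^n$, $n\ge3$, are bounded on $L^p$. The potentials are symbols of the critical sizes $A=O(|x|^{-1})$ and $V=O(|x|^{-2})$, the gauge is transversal, and zero is a regular point of $H$. The potentials may be large, singular at the origin and inhomogeneous. The range is $1<p<\infty$ if $V\ge0$, and also for smooth short-range potentials in any gauge. This extends Yajima's theorem to magnetic fields. Unlike the electric case, both endpoints fail whenever the field is nonzero. For homogeneous potentials we find the exact range of $p$. The proof treats the magnetic potential as a lower order term on the cross section, as Jia and Zhang did, and passes through the conjugate point at time $\pi$ with a singular integral on the rotation group.
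\end{abstract}

\maketitle

\noindent{\small\textbf{Key Words:} wave operators, magnetic potentials, scaling-critical potentials, $L^p$ estimates.\\
\textbf{AMS Classification:} 35P25, 35J10, 42B37, 81U05.}

\tableofcontents

\section{Introduction and main results}

The wave operators
\[
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad H_0=-\Delta,
\]
conjugate the continuous part of a Schr\"odinger operator $H$ to the free Laplacian. When they are bounded on $L^p$, estimates for functions of $-\Delta$ carry over to the same functions of $H$. For short-range electric potentials this boundedness is a theorem of Yajima \cite{Ya}. The purpose of this paper is to prove it for magnetic potentials, in all dimensions $n\ge3$, up to and including Coulomb-type decay.

\subsection{Background and motivation}
Yajima's method writes the terms of the Born series as superpositions of translations and reflections with finite total mass, and so yields bounds on $L^1$ and $L^\infty$ as well. No such argument can work for a magnetic field, because these two bounds are then false (Theorem \ref{thm:sharp}). The reason is that a magnetic potential changes the phase of a wave by an amount that does not tend to zero at high frequency.

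Jia and Zhang \cite{JZ} proved decay and Strichartz estimates for homogeneous potentials on cones. In the transversal gauge they regard a potential of Coulomb size as a first order term in an operator on the cross section. There it changes the amplitudes of waves but not their trajectories, however large it is. Their kernel is the sum of a geometric part, carried by geodesics of length at most $\pi$ on the cross section, and a diffractive part. Conjugate points are removed by cutoffs, which is enough for a $TT^*$ argument.

We treat the potential in the same way, and our splitting of the generalized eigenfunctions of $H$ resembles theirs. There are two differences. First, without homogeneity the variables do not separate, so the diffractive part has to be obtained from a scale-invariant resolvent estimate. Second, the conjugate point cannot be cut away. The rays of a plane wave with direction $\omega$ project to half circles on $\Sp$, which start at $-\omega$ and refocus at $\omega$ at time $\pi$. We continue the wave through this focus by superposing rotated waves. The resulting operator is a singular integral on $SO(n)$ with Fourier multipliers as coefficients, and we prove that it is bounded on $L^p$.

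\subsection{The setup}
Let $n\ge3$, $D=-i\nabla$, $r=|x|$ and $\hat x=x/|x|$. Unmarked norms are $L^2$ norms. We consider $H=(D-A)^2+V$, where $A$ and $V$ are real, smooth on $\R^n\setminus0$, and satisfy
\begin{equation}\label{hyp}
|\partial^\alpha A(x)|\le C_\alpha r^{-1-|\alpha|},\qquad
|\partial^\alpha V(x)|\le C_\alpha r^{-2-|\alpha|},\qquad x\cdot A(x)=0 .
\end{equation}
The last condition is the transversal gauge. It gives
\begin{equation}\label{polar}
r^{\frac{n-1}2}Hr^{-\frac{n-1}2}=-\partial_r^2+r^{-2}P(r),\qquad P(r)=-\Delta_{\Sp}+Q(r).
\end{equation}
Here $P(r)$ is symmetric on $L^2(\Sp)$, and for every $j\ge0$ the operators $(r\partial_r)^jQ(r)$, $r>0$, form a bounded family of \emph{first order} differential operators on $\Sp$.

By Hardy's inequality, the form $q(u)=\|(D-A)u\|^2+\int V|u|^2$ is bounded on $\dot H^1(\R^n)$. It therefore defines a bounded map $H:\dot H^1\to\dot H^{-1}$.

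\subsection{Main results and assumptions on $H$}

\begin{definition}\label{def:reg}
We call $H$ \emph{regular} if $H:\dot H^1\to\dot H^{-1}$ is invertible and $q(u)\ge c\|\nabla u\|^2-C\|u\|^2$ on $H^1$ for some $c>0$. We then also write $H$ for the self-adjoint operator with form domain $H^1$. The \emph{index} $\nu$ of $H$ is the supremum of those $\gamma_0\ge0$ such that, for all $0\le\gamma\le\gamma_0$,
\begin{equation}\label{index}
\|r^{-1-\gamma}H^{-1}g\|\le C_\gamma\|r^{1-\gamma}g\|\qquad\text{whenever } rg\in L^2 .
\end{equation}
We define $p_*\in[\frac{2n}{n-2},\infty]$ by
\[
\frac1{p_*}=\max\Big\{0,\ \frac12-\frac{1+\nu}n\Big\}.
\]
\end{definition}

For $\gamma=0$, \eqref{index} follows from Hardy's inequality. Invertibility is the usual requirement that zero be neither an eigenvalue nor a resonance. Negative eigenvalues are allowed. The next proposition, proved in the appendix, gives the main examples.

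\begin{proposition}\label{prop:ex}
Assume \eqref{hyp}.
\begin{enumerate}
\item If $q(u)\ge\nu_0^2\|u/r\|^2$ for some $\nu_0>0$, then $H$ is regular and $\nu\ge\nu_0$. In particular, if $V\ge0$, then $H$ is regular and $p_*=\infty$ for every $A$.
\item If $H$ is regular and $\liminf r^2V\ge0$ both as $r\to0$ and as $r\to\infty$, then $p_*=\infty$.
\end{enumerate}
\end{proposition}

Let $P_+=\mathbf 1_{(0,\infty)}(H)$.

\begin{theorem}[$L^p$ bounds]\label{thm:main}
Let $n\ge3$, assume \eqref{hyp}, and let $H$ be regular. Then $W_\pm$ exist, $W_\pm^*W_\pm=I$ and $W_\pm W_\pm^*=P_+$. Moreover
\[
\|W_\pm f\|_{L^p}\le C_p\|f\|_{L^p},\qquad \|W_\pm^*f\|_{L^{p'}}\le C_p\|f\|_{L^{p'}},\qquad 1<p<p_* .
\]
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $H$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $A\not\equiv0$, then $W_\pm$ are bounded neither on $L^1$ nor on $L^\infty$.
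\item Let $A$ and $V$ be homogeneous of degrees $-1$ and $-2$, and suppose that the lowest eigenvalue of $P-\frac{(n-1)(n-3)}4+\frac{(n-2)^2}4=P+\frac14$ is $\nu_0^2$, with $0<\nu_0<\frac{n-2}2$. For $1<p<\infty$, $W_\pm$ are bounded on $L^p$ if and only if $p<n/(\frac{n-2}2-\nu_0)$.
\end{enumerate}
\end{theorem}

For smooth short-range potentials no gauge condition is needed.

\begin{corollary}[Yajima's theorem with a magnetic field]\label{cor:short}
Let $n\ge3$, and let $A,V$ be real and smooth on $\R^n$. Suppose that for some $\epsilon>0$ and all $\alpha$,
\[
|\partial^\alpha A|\le C_\alpha\langle x\rangle^{-1-\epsilon-|\alpha|},\qquad
|\partial^\alpha V|\le C_\alpha\langle x\rangle^{-2-\epsilon-|\alpha|},
\]
and that $Hu=0$ has no nonzero solution in $\dot H^1$. Then $W_\pm$ are bounded on $L^p$ for all $1<p<\infty$. If $dA\not\equiv0$, they are unbounded on $L^1$ and on $L^\infty$.
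\end{corollary}

\begin{remark}
We have $F(H)P_+=W_\pm F(H_0)W_\pm^*$ and $F(H_0)=W_\pm^*F(H)P_+W_\pm$. So Theorem \ref{thm:main} gives, for every bounded Borel function $F$,
\[
\|F(H)P_+\|_{L^p\to L^q}\sim\|F(-\Delta)\|_{L^p\to L^q},\qquad p,q\in(p_*',p_*),
\]
with constants independent of $F$. In this range the Euclidean dispersive, Strichartz, uniform Sobolev, Bochner--Riesz and local smoothing estimates all hold for $HP_+$. In Theorem \ref{thm:sharp}(2) the upper limit is the exponent $p(\alpha)$ of \cite{JZ}.
\end{remark}

\begin{remark}
We do not treat $n=2$, rough coefficients, or a zero eigenvalue or resonance.
\end{remark}

\subsection{Literature review}
After \cite{Ya}, the $L^p$ theory of wave operators was developed mainly for electric potentials; see Beceanu and Schlag \cite{BS} and the references there. For critical potentials we know two results. Miao, Su and Zheng \cite{MSZ} treated $-\Delta+a|x|^{-2}$ with constant $a$. Fanelli, Su, Wang, Zhang and Zheng \cite{FSWZZ} treated intertwining operators between homogeneous electromagnetic operators in the plane. Both use separation of variables and explicit information on the angular eigenfunctions. For $n\ge3$ and a nonzero magnetic field, we know of no earlier $L^p$ bound for $W_\pm$ with $p\ne2$, even for small $A\in C_c^\infty$.

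Individual estimates for magnetic operators have instead been proved one at a time. Strichartz estimates for short-range potentials are due to Erdo\u gan, Goldberg and Schlag \cite{EGS} and to D'Ancona, Fanelli, Vega and Visciglia \cite{DFVV}. Beceanu and Kwon \cite{BK} proved the $L^1\to L^\infty$ decay estimate in $\R^3$, an endpoint that our theorem does not give. Homogeneous critical potentials are studied in \cite{FFFP,JZ1,JZ,YZZ}, and the effect of conjugate points on decay in \cite{JZ3}. Existence and completeness of $W_\pm$ for smooth potentials in the transversal gauge go back to Loss and Thaller \cite{LT}.

Besides \cite{JZ}, the proof borrows several known ideas. The multiplier in Section \ref{sec:res} comes from the radiation estimates of \cite{IS,BVZ}, and conjugating the resolvent by $e^{i\lambda r}$ follows Vasy \cite{Va}. The amplitudes $a_\pm$ are those of Isozaki and Kitada \cite{IK}. At a fixed energy, the continuation of a plane wave through the forward direction is due to Melrose and Zworski \cite{MZ}, and the pseudodifferential nature of the magnetic scattering matrix was studied by Roux and Yafaev \cite{RY}. The reduction of the spherical wave to a one-dimensional singular integral is modelled on the low energy analysis in \cite{Ya}. What we add is a construction that is uniform over all energies, in a form to which $L^p$ theory applies.

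\subsection{The structure of this paper}
Section \ref{sec:tools} introduces the symbol classes and the singular integrals on $SO(n)$. Section \ref{sec:res} proves the resolvent estimate and describes outgoing waves with localized sources. Section \ref{sec:eig} constructs the generalized eigenfunctions. Section \ref{sec:proof} proves Theorems \ref{thm:main} and \ref{thm:sharp}, and the appendix proves Proposition \ref{prop:ex} and Corollary \ref{cor:short}.

Complex conjugation replaces $A$ by $-A$, preserves all hypotheses, and exchanges $W_+$ with $W_-$. We therefore consider only $W_-$.

\section{Some microlocal and harmonic analysis tools}\label{sec:tools}

\subsection{Scale-invariant symbols}
Throughout, $\tau=|x||\xi|$. Let $S^m$ consist of the smooth functions on $(\R^n\setminus0)^2$ with
\[
|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\,\tau^m|x|^{-|\alpha|}|\xi|^{-|\beta|}.
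\]
Let $S^m_+$ be the subspace of those that vanish for $\tau\le1$, and put $S_+^{-\infty}=\bigcap_mS_+^m$. We use the same notation on conic subsets. Asymptotic sums exist in $S^m_+$, by the usual argument with cutoffs in $\tau$. Note that $e^{ix\cdot\xi}S_+^{-\infty}=S_+^{-\infty}$.

Let $\F$ be the space of $f$ with $\hat f\in C_c^\infty(\R^n\setminus0)$. It is dense in $L^2\cap L^p$ for $1<p<\infty$. For $f\in\F$ put
\[
\T[e]f(x)=(2\pi)^{-n/2}\int e(x,\xi)\hat f(\xi)\,d\xi .
\]

\begin{lemma}\label{lem:kernel}
Let $0\le\kappa<n$ and $1<p<n/\kappa$, and let $\mathbf 1_j$ be the indicator of $\{2^j\le|x|<2^{j+1}\}$. Suppose that the operators $\mathbf 1_jT\mathbf 1_k$, $|j-k|\le2$, are uniformly bounded on $L^p$, and that the kernel of $T$ satisfies
\[
|K(x,y)|\lesssim|x|^{-n}\quad(|y|\le|x|/2),\qquad
|K(x,y)|\lesssim|x|^{-\kappa}|y|^{\kappa-n}\quad(|y|\ge2|x|).
\]
Then $T$ is bounded on $L^p$.
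\end{lemma}

\begin{proof}
By H\"older's inequality, $\mathbf 1_jT\mathbf 1_k$ has norm $O(2^{-(j-k)n/p'})$ for $j>k+2$, and $O(2^{-(k-j)(n/p-\kappa)})$ for $k>j+2$. Sum by Young's inequality on $\ell^p$.
\end{proof}

\begin{lemma}\label{lem:op}
If $a\in S^0_+$, then $\T[e^{ix\cdot\xi}a]$ is bounded on $L^p$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
On each annulus $|x|\sim2^j$, rescaling turns $a$ into a symbol of class $S^0_{1,0}$, with uniform bounds. This controls the diagonal blocks \cite[Ch.~VI]{St}. Since only frequencies $|\xi|\ge1/|x|$ occur, the kernel is $O(|x|^{N-n}|x-y|^{-N})$ for every $N>n$. Apply Lemma \ref{lem:kernel} with $\kappa=0$.
\end{proof}

\subsection{Singular integrals on the rotation group}
Fix $\delta\in(0,\frac18]$ and let $\g=\mathfrak{so}(n)$. Choose $\psi\in C_c^\infty(\g)$ equal to $1$ near $0$, with support so small that $\exp$ is a diffeomorphism near it and $|e^Z\omega-\omega|\le\delta$ for $Z\in\operatorname{supp}\psi$, $\omega\in\Sp$.

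Let $\Sigma^m$ consist of the smooth functions on $(\R^n\setminus0)\times\g^*$ with
\[
|\partial_\xi^\alpha\partial_L^\beta\sigma(\xi,L)|\le C_{\alpha\beta}|\xi|^{-|\alpha|}\langle L\rangle^{m-|\beta|}.
\]
For $\sigma\in\Sigma^m$ and a smooth function $e(x,\xi)$ we define
\begin{equation}\label{sharp}
(\sigma\#e)(x,\xi)=\sigma(\xi,D_Z)\big[\psi(Z)e(x,e^Z\xi)\big]\Big|_{Z=0}
=\int_\g k(\xi,Z)\,e(x,e^Z\xi)\,dZ .
\end{equation}
Here $k(\xi,Z)=\psi(Z)(2\pi)^{-\dim\g}\int e^{-i\langle L,Z\rangle}\sigma(\xi,L)\,dL$. This is a compactly supported distribution in $Z$ of fixed finite order, uniformly in $\xi$, and so is each $|\xi|^{|\alpha|}\partial_\xi^\alpha k$.

\begin{proposition}\label{prop:rot}
Let $\sigma\in\Sigma^0$. Then $\T[\sigma\#e]=\T[e]\,\mathcal S$, where $\mathcal S:\F\to\F$ is bounded on $L^p(\R^n)$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
Changing $\xi$ to $e^{-Z}\xi$ gives the formula, with
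\[
\mathcal Sf(x)=\int_\g\big[k(D,Z)f\big](e^{-Z}x)\,dZ .
\]

First let $(\sigma_j)$ be a bounded family of symbols of order zero on $\g^*$, independent of $\xi$. Let $k_j$ be the corresponding kernels and $T_jf(x)=\int k_j(Z)f(e^{-Z}x)\,dZ$. We claim that
\begin{equation}\label{vector}
\Big\|\Big(\sum_j|T_jf_j|^2\Big)^{1/2}\Big\|_{L^p}\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^p},
\end{equation}
with a constant controlled by finitely many seminorms of the family. The operators $\widetilde T_jF(g)=\int k_j(Z)F(e^{-Z}g)\,dZ$ form a bounded family of pseudodifferential operators of order zero on the compact manifold $SO(n)$. The $\ell^2$-valued Calder\'on--Zygmund theorem gives \eqref{vector} for $\widetilde T_j$ on $L^p(SO(n))$. Apply this to $F_j(g)=f_j(gx)$, for which $\widetilde T_jF_j(g)=(T_jf_j)(gx)$, and integrate the $p$-th power in $x$. This proves \eqref{vector}; it is the transference principle of \cite{CW}.

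For general $\sigma$, take a radial $\phi\in C_c^\infty(\{\frac12\le|\xi|\le2\})$ with $\sum_j\phi(2^{-j}\xi)^2=1$. Expand in Fourier series on $[-\pi,\pi]^n$:
\[
\phi(\xi)\sigma(2^j\xi,L)=\sum_{l\in\mathbb Z^n}e^{il\cdot\xi}\sigma_{jl}(L).
\]
For every $N$, the family $\langle l\rangle^N\sigma_{jl}$ is bounded among symbols of order zero. With $\phi_l(\xi)=e^{il\cdot\xi}\phi(\xi)$ we have
\[
\mathcal S=\sum_l\sum_jT_{jl}\,\phi_l(2^{-j}D).
\]
Rotations preserve annuli, so the $j$-th term has frequencies $|\xi|\sim2^j$. By the Littlewood--Paley inequality and \eqref{vector},
\[
\Big\|\sum_jT_{jl}\phi_l(2^{-j}D)f\Big\|_{L^p}
\lesssim\langle l\rangle^{-N}\Big\|\Big(\sum_j|\phi_l(2^{-j}D)f|^2\Big)^{1/2}\Big\|_{L^p}
\lesssim\langle l\rangle^{n+1-N}\|f\|_{L^p}.
\]
Take $N$ large and sum over $l$.
\end{proof}

Let $\ell(x,\xi)\in\g^*$ be the angular momentum, $\langle\ell(x,\xi),Z\rangle=x\cdot Z\xi$. We normalize the invariant norm on $\g^*$ so that $|\ell|=\tau$ when $x\perp\xi$. Put
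\[
\OO=\{|\hat x\cdot\hat\xi|\le1-2\delta\},\qquad \OO_0=\{x\cdot\xi=0\}.
\]

\begin{lemma}\label{lem:exp}
\begin{enumerate}
\item If $\sigma\in\Sigma^m$ and $a\in S^0_+$, then
\[
e^{-ix\cdot\xi}\,\sigma\#(e^{ix\cdot\xi}a)-\sigma(\xi,\ell(x,\xi))\,a\in S_+^{m-1}(\OO).
\]
\item For every $b\in S^m_+(\OO_0)$ there is $\sigma\in\Sigma^m$ with $\sigma(\xi,\ell(x,\xi))=b(x,\xi)$ on $\OO_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the standard expansion \cite[Ch.~VIII, \S7]{Ta}. If $\sigma$ has order $m$, $b\in C_c^\infty$, and $\varphi$ is real with $d\varphi\ne0$ on $\operatorname{supp}b$, then
\[
e^{-i\tau\varphi}\sigma(D)(e^{i\tau\varphi}b)-\sigma(\tau\,d\varphi)b
\]
is a symbol of order $m-1$ in $\tau\ge1$, smoothly in parameters. Apply it with $\varphi(Z)=\hat x\cdot e^Z\hat\xi$ and $b(Z)=\psi(Z)a(x,e^Z\xi)$. The differential $d\varphi$ vanishes only where $\hat x=\pm e^Z\hat\xi$. On $\OO$ this does not happen, because $|\varphi|\le1-\delta$ on $\operatorname{supp}\psi$. Finally $\tau\,d\varphi(0)=\ell(x,\xi)$.

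(2) Let $\Pi_\xi$ be the orthogonal projection of $\g^*$ onto $\ell(\xi^\perp,\xi)$. Let $\mathbf x(\xi,L)\in\xi^\perp$ be the solution of $\ell(\mathbf x,\xi)=\Pi_\xi L$. Take
\[
\sigma(\xi,L)=\theta\big(|\Pi_\xi L|^2/|L|^2\big)\,b(\mathbf x(\xi,L),\xi),
\]
where $\theta$ is smooth, vanishes on $[0,\frac14]$, and $\theta(1)=1$. On the support of $\sigma$ we have $|\mathbf x||\xi|\sim|L|\ge1$, so $\sigma\in\Sigma^m$.
\end{proof}

\section{The outgoing resolvent}\label{sec:res}

In this section $H$ is regular. The substitution $(A,V)\mapsto(\mu A(\mu\,\cdot),\mu^2V(\mu\,\cdot))$ preserves the constants in \eqref{hyp} and \eqref{index}, and the norm of $H^{-1}$. All estimates below are uniform under it.

Write $u=e^{i\lambda r}r^{-\frac{n-1}2}w$ and $g=e^{i\lambda r}r^{-\frac{n-1}2}f$. By \eqref{polar}, the equation $(H-\lambda^2)u=g$ becomes
\[
L_\lambda w:=-w''-2i\lambda w'+r^{-2}P(r)w=f .
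\]
Primes denote $r$-derivatives. Norms of $w$ and $f$ are taken in $L^2(dr\,d\hat x)$, while $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Sp)$. Put $\Lambda=(1-\Delta_{\Sp})^{1/2}$, and let $X$ be the space with norm
\[
\|w\|_X=\|w'\|+\|r^{-1}\Lambda w\|\sim\|r^{-\frac{n-1}2}w\|_{\dot H^1}.
\]

\subsection{A uniform radiation estimate}
Let $w\in X$ be smooth and solve $(L_1-i\epsilon)w=f$, with $\epsilon\ge0$ and $rf\in L^2$. Pair the equation with $w$, take imaginary parts, and integrate over $(0,r)$. Boundary terms at $0$ vanish along a sequence, since $|w'|^2+r^{-2}|\Lambda w|^2$ is integrable. We get
\[
|w(r)|^2+\Im\langle w'(r),w(r)\rangle+\epsilon\int_0^r|w|^2=-\Im\int_0^r\langle f,w\rangle .
\]
Hence
\begin{equation}\label{flux}
|w(r)|^2\le|w'(r)|^2+2\|rf\|\,\|w/r\|,\qquad \epsilon\|w\|^2\le\|rf\|\,\|w/r\| .
\end{equation}

\begin{lemma}\label{lem:uniq}
Assume only \eqref{hyp}. If $\lambda>0$, $w\in X$ and $L_\lambda w=0$, then $w=0$.
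\end{lemma}

\begin{proof}
Scale to $\lambda=1$. By \eqref{flux}, $w\in L^2$. So $u\in H^1$, and $Hu=u$ on $\R^n\setminus0$. We use the theorem of Ikebe and Uchiyama \cite{IU}: if the magnetic field and the electric potential are $o(1/r)$, an $L^2$ solution of $Hu=Eu$ with $E>0$ in an exterior domain vanishes near infinity. Unique continuation in $\R^n\setminus0$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lap}
Let $\lambda>0$, $0<\epsilon\le1$, $g\in L^2$ and $u=(H-\lambda^2(1+i\epsilon))^{-1}g$. Then
\begin{equation}\label{lap}
\|w\|_X\le C\|rf\|,
\end{equation}
with $C$ independent of $\lambda$ and $\epsilon$. As $\epsilon\to0$, $w$ converges weakly in $X$ to the unique solution $L_\lambda^{-1}f\in X$ of $L_\lambda w=f$. Thus $L_\lambda^{-1}:r^{-1}L^2\to X$ is bounded, uniformly in $\lambda$.
\end{proposition}

\begin{proof}
We may assume that $\lambda=1$ and $g\in C_c^\infty(\R^n\setminus0)$. Then $w\in X$ is smooth, decays exponentially at infinity, and solves $(L_1-i\epsilon)w=f$. Pair this equation with $2rw'+\epsilon rw$ and take real parts. The two terms containing $\epsilon r\Im\langle w',w\rangle$ cancel, and we obtain
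\[
\int_0^\infty(1+\epsilon r)\big(|w'|^2+r^{-2}\langle Pw,w\rangle\big)dr
=\int_0^\infty r^{-1}\langle P'w,w\rangle\,dr+\Re\int_0^\infty r\langle f,2w'+\epsilon w\rangle\,dr .
\]
Because $Q$ has order one,
\[
\langle Pw,w\rangle\ge\tfrac12|\Lambda w|^2-C|w|^2,\qquad |\langle rP'w,w\rangle|\le C|\Lambda w||w| .
\]
Also $\epsilon\|w\|\le\|rf\|+\|w/r\|$, by \eqref{flux}. Therefore
\begin{equation}\label{apriori}
\|w\|_X\le C\big(\|rf\|+\|w/r\|\big).
\end{equation}

We next localize the last term. For large $r$, \eqref{flux} gives
\[
\|w/r\|^2_{L^2(r>R)}\le R^{-2}\|w'\|^2+2R^{-1}\|rf\|\,\|w/r\| .
\]
For small $r$, take $\chi\in C_c^\infty(\{r<2\})$ equal to $1$ for $r\le1$. Then
\[
H(\chi u)=\chi g+(1+i\epsilon)\chi u+[H,\chi]u
\]
has $\dot H^{-1}$ norm at most $C(\|rg\|+\|u\|_{L^2(r<2)})$. The invertibility of $H$ and Hardy's inequality give the same bound for $\|w/r\|_{L^2(r<1)}$. Fixing $R$ large, we deduce from \eqref{apriori} that
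\begin{equation}\label{compact}
\|w\|_X\le C\big(\|rf\|+\|w\|_{L^2(r<R)}\big).
\end{equation}

Suppose that \eqref{lap} fails. Then there are rescalings $H_j$ of $H$, numbers $\epsilon_j$, and solutions $w_j$, with $\|rf_j\|\to0$ and $\|w_j\|_{L^2(r<R)}=1$. By \eqref{compact} and Rellich's theorem, a subsequence converges weakly in $X$ and strongly in $L^2(r<R)$ to some $w\ne0$. The second inequality in \eqref{flux} forces $\epsilon_j\to0$. Along a further subsequence the potentials converge in $C^\infty(\R^n\setminus0)$ to potentials satisfying \eqref{hyp}. So $w$ contradicts Lemma \ref{lem:uniq}.

The remaining assertions follow from weak compactness, Lemma \ref{lem:uniq} and density.
\end{proof}

\begin{proposition}\label{prop:complete}
The operators $W_\pm$ exist, $W_\pm^*W_\pm=I$ and $W_\pm W_\pm^*=P_+$.
\end{proposition}

\begin{proof}
Let $R(z)=(H-z)^{-1}$. By \eqref{lap} and its complex conjugate, $r^{-1}\Lambda R(z)r^{-1}$ is bounded on $L^2$, uniformly for $0<|\Im z|\le\Re z$. Put $B=r^{-1}\Lambda^{1/2}$. Duality and complex interpolation give the same bound for $BR(z)B^*$. So $B$ is $H$-smooth, and likewise $H_0$-smooth, on every compact interval in $(0,\infty)$.

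By \eqref{polar}, $H-H_0=B^*MB$ as forms on $H^1$, with $M$ bounded. The Kato--Lavine theorem \cite[Theorem XIII.31]{RS} says that under these conditions the wave operators exist and are complete over each such interval. Now exhaust $(0,\infty)$ by intervals.
\end{proof}

\subsection{Waves with localized sources}
From now on we fix $\kappa=\frac{n-2}2-\gamma>0$, where $\gamma=0$ or $0<\gamma<\nu$. Every $p\in(1,p_*)$ satisfies $p<n/\kappa$ for some such choice.

\begin{proposition}\label{prop:conormal}
Let $g\in|\xi|^2S_+^{-\infty}$, and write
\[
(H-|\xi|^2-i0)^{-1}g(\cdot,\xi)=e^{i|x||\xi|}v(x,\xi).
\]
Then, for all $\alpha$ and $\beta$,
\begin{align}
|\partial_x^\alpha\partial_\xi^\beta v|&\le C_{\alpha\beta}\,\tau^{-\frac{n-1}2}|x|^{-|\alpha|}|\xi|^{-|\beta|},&&\tau\ge1,\label{far}\\
|\partial_\xi^\beta v|&\le C_\beta\,\tau^{-\kappa}|\xi|^{-|\beta|},&&\tau\le1.\label{near}
\end{align}
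\end{proposition}

\begin{proof}
By scaling we may assume that $\lambda=|\xi|\in[\frac12,2]$. Let $\X$ be the Fr\'echet space of those $w$ with $r^{j-1}\Lambda^k\partial_r^jw\in L^2$ for all $j,k\ge0$. We first show that
\begin{equation}\label{mapping}
L_\lambda^{-1}:r^{-2}\X\to\X\qquad\text{and}\qquad\partial_rL_\lambda^{-1}:r^{-2}\X\to r^{-2}\X
\end{equation}
are continuous, uniformly in $\lambda$. Let $f\in r^{-2}\X$ and $w=L_\lambda^{-1}f$.

\emph{Step 1: angular derivatives.} If $\Omega$ is a rotation field, then
\[
L_\lambda\Omega w=\Omega f-r^{-2}[\Omega,Q]w .
\]
The right side lies in $r^{-1}L^2$, since $[\Omega,Q]$ has order one. Proposition \ref{prop:lap}, applied to difference quotients along the rotation, gives $\Omega w\in X$. By iteration, $\Lambda^kw\in X$ for all $k$.

\emph{Step 2: radial derivatives.} Put $h=f-r^{-2}Pw$, so that $r\Lambda^kh\in L^2$ for all $k$. We have $(e^{2i\lambda r}w')'=-e^{2i\lambda r}h$ and $w'\in L^2$. Hence
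\begin{equation}\label{ode}
w'(r)=\int_0^\infty e^{2i\lambda t}h(r+t)\,dt .
\end{equation}
Suppose that $r^{i-1}\Lambda^k\partial_r^iw\in L^2$ for $i\le j$ and all $k$. Then $r^{j+1}\Lambda^k\partial_r^jh\in L^2$. Differentiate \eqref{ode} $j$ times and use Hardy's inequality
\[
\Big\|r^j\int_r^\infty F\Big\|\le2\|r^{j+1}F\| .
\]
This gives $r^j\Lambda^k\partial_r^{j+1}w\in L^2$. By induction, $w\in\X$ and $h\in r^{-2}\X$. An integration by parts in \eqref{ode} yields
\[
2i\lambda w'(r)=-h(r)-\int_0^\infty e^{2i\lambda t}h'(r+t)\,dt .
\]
The same Hardy inequality now shows that $w'\in r^{-2}\X$. This proves \eqref{mapping}.

\emph{Step 3: the bound \eqref{far}.} By uniqueness in $X$,
\[
L_\lambda^{-1}-L_\mu^{-1}=2i(\lambda-\mu)L_\lambda^{-1}\partial_rL_\mu^{-1}.
\]
So both maps in \eqref{mapping} depend smoothly on $\lambda$. Our source $f=e^{-i\lambda r}r^{\frac{n-1}2}g$ is a smooth function of $\xi$ with values in $r^{-2}\X$. Hence $w=r^{\frac{n-1}2}v$ satisfies $\partial_\xi^\beta w\in\X$ and $\partial_\xi^\beta w'\in r^{-2}\X$.

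By Sobolev embedding on dyadic annuli, $(r\partial_r)^j\Lambda^k\partial_\xi^\beta w'=O(r^{-3/2})$ pointwise. Integrating in $r$, we see that all $(r\partial_r)^j\Lambda^k\partial_\xi^\beta w$ are bounded for $r\ge\frac12$. This is \eqref{far}.

\emph{Step 4: the bound \eqref{near}.} Put $u_\beta=\partial_\xi^\beta(e^{i\lambda r}v)$. These functions are locally in $H^1(\R^n)$. Since $g$ vanishes for $r<\frac12$, they solve a system
\[
Hu_\beta=\sum_{\beta'\le\beta}c_{\beta\beta'}(\xi)u_{\beta'},\qquad r<\tfrac12,
\]
with bounded $c_{\beta\beta'}$. Apply \eqref{index} to $\chi u_\beta$, where $\chi$ is a cutoff equal to $1$ near $0$. If $r^{-1-\gamma'}u_{\beta'}\in L^2$ near $0$ for all $\beta'\le\beta$, the same then holds with $\min(\gamma'+2,\gamma)$ in place of $\gamma'$. We start from $\gamma'=0$, which is Hardy's inequality, and reach $\gamma'=\gamma$ in finitely many steps.

Thus $\|u_\beta\|_{L^2(r\sim\rho)}\lesssim\rho^{1+\gamma}$ for $\rho\lesssim1$. Interior elliptic estimates on rescaled annuli give $|u_\beta|\lesssim r^{1+\gamma-n/2}=r^{-\kappa}$. This implies \eqref{near}.
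\end{proof}

\section{The generalized eigenfunctions}\label{sec:eig}

We say that $e(x,\xi)$ is an \emph{approximate solution} on a conic set if $(H-|\xi|^2)e\in|\xi|^2S_+^{-\infty}$ there. We have
\begin{equation}\label{conj}
e^{-ix\cdot\xi}(H-|\xi|^2)(e^{ix\cdot\xi}a)=2\xi\cdot(D-A)a+Ha .
\end{equation}

\subsection{The construction away from the conjugate point}
For $\hat x\ne\mp\hat\xi$ define
\[
m_\pm(x,\xi)=\exp\Big(-i\int_0^{\pm\infty}\hat\xi\cdot A(x+t\hat\xi)\,dt\Big).
\]

\begin{lemma}\label{lem:IK}
There are $a_\pm\in S^0_+$ such that, on $\{\pm\hat x\cdot\hat\xi\ge-1+\delta\}$, the functions $e_\pm=e^{ix\cdot\xi}a_\pm$ are approximate solutions and $a_\pm-m_\pm\in S^{-1}$. Moreover $m_\pm=1$ when $\hat x=\pm\hat\xi$.
\end{lemma}

\begin{proof}
Work on $\Gamma_\pm=\{\pm\hat x\cdot\hat\xi\ge-1+\delta/2\}$. For $\pm t\ge0$, the point $(x+t\hat\xi,\xi)$ stays in $\Gamma_\pm$, and $|x+t\hat\xi|\ge c_\delta(|x|+|t|)$. So the operator
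\[
I_\pm b=\int_0^{\pm\infty}b(x+t\hat\xi,\xi)\,dt
\]
maps $|\xi|S^m(\Gamma_\pm)$ to $S^{m+1}(\Gamma_\pm)$ when $m<-1$. It satisfies $\hat\xi\cdot\nabla_xI_\pm b=-b$.

The integrand defining $m_\pm$ has the borderline order, and here we use the gauge condition:
\[
\hat\xi\cdot A(x+t\hat\xi)=-t^{-1}x\cdot A(x+t\hat\xi).
\]
Use the left side for $|t|\lesssim|x|$ and the right side for $|t|\gtrsim|x|$, with a smooth cutoff in $t/|x|$. This shows that the integral converges and that $m_\pm\in S^0(\Gamma_\pm)$. The integrand vanishes when $x$ is parallel to $\xi$. We also have
\begin{equation}\label{transport}
\xi\cdot(D-A)m_\pm=0,\qquad|m_\pm|=1 .
\end{equation}

Put $a_0=m_\pm$ and
\[
a_{j+1}=-m_\pm I_\pm\Big(\frac{Ha_j}{2i|\xi|m_\pm}\Big).
\]
Then $a_j\in S^{-j}(\Gamma_\pm)$ and $2\xi\cdot(D-A)a_{j+1}=-Ha_j$. Sum the $a_j$ asymptotically, multiply by a cutoff in $\hat x\cdot\hat\xi$, and use \eqref{conj}.
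\end{proof}

\subsection{The passage through the conjugate point}
The incoming wave $e_-$ is not a solution near the forward direction $\hat x=\hat\xi$, but $e_+$ and its small rotations are. We match the two on $\OO$.

\begin{proposition}\label{prop:match}
There is $\sigma\in\Sigma^0$ such that $\sigma\#e_+$ is an approximate solution on $\{\hat x\cdot\hat\xi\ge-1+2\delta\}$ and
\[
\sigma\#e_+-e_-\in S_+^{-\infty}(\OO).
\]
\end{proposition}

\begin{proof}
Let $\sigma\in\Sigma^0$ be arbitrary. If $\hat x\cdot\hat\xi\ge-1+2\delta$ and $Z\in\operatorname{supp}\psi$, then $\hat x\cdot e^Z\hat\xi\ge-1+\delta$. Since $|e^Z\xi|=|\xi|$,
\[
(H-|\xi|^2)(\sigma\#e_+)=\sigma\#\big((H-|\xi|^2)e_+\big).
\]
The kernel $k$ in \eqref{sharp} has finite order, so the right side lies in $|\xi|^2S_+^{-\infty}$ on this set.

We now choose $\sigma$. Put $T\sigma=e^{-ix\cdot\xi}\sigma\#e_+$ on $\OO$. By Lemma \ref{lem:exp} and $|m_+|=1$, for each $b\in S^m_+(\OO_0)$ there is $\sigma_b\in\Sigma^m$ with $T\sigma_b-b\in S_+^{m-1}(\OO_0)$: extend $b/m_+$. Apply this to $a_-$, then to the remainder, and so on. An asymptotic sum gives $\sigma\in\Sigma^0$ such that
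\[
d:=T\sigma-a_-\in S^0_+(\OO),\qquad d|_{\OO_0}\in S_+^{-\infty}(\OO_0).
\]

Both $\sigma\#e_+$ and $e_-$ are approximate solutions on $\OO$. By \eqref{conj},
\[
2\xi\cdot(D-A)d+Hd\in|\xi|^2S_+^{-\infty}(\OO).
\]
If $d\in S_+^m(\OO)$, this equation and \eqref{transport} give
\[
\hat\xi\cdot\nabla_x(d/m_+)\in|\xi|S_+^{m-2}(\OO).
\]
Integrate along the segment from $x-(x\cdot\hat\xi)\hat\xi$ to $x$. The segment starts on $\OO_0$, stays in $\OO$, and has length at most $|x|$. Its points have norm comparable to $|x|$. Hence $d\in S_+^{m-1}(\OO)$. By induction, $d\in S_+^{-\infty}(\OO)$.
\end{proof}

Choose a smooth function $\chi_+$ with $\chi_+(s)=0$ for $s\le1-3\delta$ and $\chi_+(s)=1$ for $s\ge1-2\delta$. Put $\chi_-=1-\chi_+$. The \emph{geometric part} of the eigenfunction is
\begin{equation}\label{G}
G(x,\xi)=\chi_-(\hat x\cdot\hat\xi)\,e_-+\chi_+(\hat x\cdot\hat\xi)\,\sigma\#e_+ .
\end{equation}
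The cutoffs vary only within $\OO$, where $G=e_-+\chi_+e^{ix\cdot\xi}d$. Therefore $G$ is an approximate solution everywhere:
\[
g:=(H-|\xi|^2)G\in|\xi|^2S_+^{-\infty}.
\]
Let $v$ be the function that Proposition \ref{prop:conormal} associates with this $g$. We call $e^{i|x||\xi|}v$ the \emph{diffractive part}.

\begin{lemma}\label{lem:G}
The operator $J=\T[G]$ is bounded on $L^p$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
The first term of \eqref{G} is covered by Lemma \ref{lem:op}. For the second, expand $\chi_+(\hat x\cdot\hat\xi)=\sum_lc_lY_l(\hat x)Y_l(\hat\xi)$ in real spherical harmonics. The coefficients $c_l$ decay rapidly. By Proposition \ref{prop:rot},
\[
\T[\chi_+\,\sigma\#e_+]=\sum_lc_l\,Y_l(\hat x)\,\T[e_+]\,\mathcal S\,Y_l(D/|D|).
\]
The two middle factors are bounded on $L^p$. The norms of the outer factors grow at most polynomially, by Mikhlin's theorem for the last one.
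\end{proof}

\subsection{The representation of the wave operator}

\begin{theorem}\label{thm:rep}
For $f\in\F$,
\[
W_-f=\T\big[G-e^{i|x||\xi|}v\big]f .
\]
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{incoming}
\|(J-I)e^{-itH_0}f\|\to0\qquad\text{as }t\to-\infty .
\end{equation}
In the second term of \eqref{G}, write $\xi=\lambda\omega$ and use \eqref{sharp}. The phase is $\lambda x\cdot e^Z\omega-t\lambda^2$. On the support of $\chi_+\psi$ we have $x\cdot e^Z\omega\ge(1-4\delta)|x|\ge|x|/2$. So for $t<0$ the $\lambda$-derivative of the phase is at least $c(|x|+|t|)$. The pairing in $Z$ costs only a fixed power of $\langle x\rangle$. Integration by parts in $\lambda$ shows that this term is $O((|x|+|t|)^{-N})$ for every $N$.

What remains of $(J-I)e^{-itH_0}f$ is an oscillatory integral with phase $x\cdot\xi-t|\xi|^2$ and amplitude $(\chi_-a_--1)\hat f$. It is $O((|x|+|t|)^{-N})$ unless $|x|\sim|t|$. In that region the critical point $\xi=x/2t$ has $\hat\xi=-\hat x$, where $\chi_-a_--1=O(|t|^{-1})$ by Lemma \ref{lem:IK}. Stationary phase gives the bound $O(|t|^{-n/2-1})$ on a set of measure $O(|t|^n)$. This proves \eqref{incoming}.

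The function $Jf$ is smooth and vanishes near $0$, and $HJf-JH_0f=\T[g]f\in L^2$. So $Jf$ lies in the domain of $H$. By \eqref{incoming} and Proposition \ref{prop:complete}, $e^{itH}Je^{-itH_0}f\to W_-f$ as $t\to-\infty$. Taking the Abel limit, we get
\begin{align*}
W_-f&=Jf-i\lim_{\epsilon\to0}\int_{-\infty}^0e^{\epsilon t}e^{itH}\T[g]e^{-itH_0}f\,dt\\
&=Jf-\lim_{\epsilon\to0}(2\pi)^{-n/2}\int(H-|\xi|^2-i\epsilon)^{-1}g(\cdot,\xi)\,\hat f(\xi)\,d\xi .
\end{align*}
By Proposition \ref{prop:lap}, the integrand converges weakly in $rL^2$ and is bounded there, uniformly on $\operatorname{supp}\hat f$. The theorem follows.
\end{proof}

\section{The $L^p$ estimates}\label{sec:proof}

\subsection{The proof of Theorem \ref{thm:main}}
In view of Proposition \ref{prop:complete}, Lemma \ref{lem:G} and Theorem \ref{thm:rep}, it remains to bound $\T[e^{i|x||\xi|}v]$ on $L^p$ for $1<p<n/\kappa$. The estimate for $W_-^*$ then follows by duality.

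Put $r=|x|$ and $s=|y|$. Let $M(t)=t^{-\kappa}$ for $t\le1$, and $M(t)=t^{-(n-1)/2}$ for $t\ge1$. By \eqref{far} and \eqref{near}, $v(x,\lambda\omega)$ is smooth in $\omega$, with all derivatives $O(M(\lambda r))$. Stationary phase on the sphere gives
\[
\int_{\Sp}e^{-i\lambda y\cdot\omega}v(x,\lambda\omega)\,d\omega=\sum_\pm e^{\pm i\lambda s}v_\pm(x,y,\lambda),
\]
where
\begin{equation}\label{vpm}
\big|(r\partial_r)^i(s\partial_s)^j(\lambda\partial_\lambda)^kv_\pm\big|\lesssim M(\lambda r)(1+\lambda s)^{-\frac{n-1}2}.
\end{equation}
This holds for all $j,k$ if $i=0$, and for all $i,j,k$ if $\lambda r\ge1$. The kernel of our operator is
\[
K(x,y)=(2\pi)^{-n}\sum_\pm\int_0^\infty e^{i\lambda(r\pm s)}v_\pm(x,y,\lambda)\,\lambda^{n-1}d\lambda .
\]
We check the hypotheses of Lemma \ref{lem:kernel}.

\emph{Off the diagonal.} If $s\notin(r/2,2r)$, then $|r\pm s|\sim r+s$. Decompose dyadically in $\lambda$ and integrate by parts. Since $M(t)\le t^{-\kappa}$ and $\kappa<n$,
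\[
|K(x,y)|\lesssim\sum_{j\in\mathbb Z}2^{jn}(2^jr)^{-\kappa}\big(1+2^j(r+s)\big)^{-N}\lesssim r^{-\kappa}(r+s)^{\kappa-n}.
\]
This gives both required kernel bounds.

\emph{Near the diagonal.} By scaling, assume $r\sim s\sim1$. Bounded values of $\lambda$ contribute a bounded kernel. For large $\lambda$, \eqref{vpm} says that $\lambda^{n-1}v_\pm$ is an amplitude of order zero in $(r,s,\lambda)$, uniformly in $\hat x$ and $\hat y$. So the term with phase $\lambda(r+s)$ has a bounded kernel. For fixed $\hat x$ and $\hat y$, the term with phase $\lambda(r-s)$ is a pseudodifferential operator of order zero in one variable. It is bounded from $L^p(ds)$ to $L^p(dr)$, uniformly in $\hat x$ and $\hat y$. Minkowski's and H\"older's inequalities in $\hat y$, followed by integration in $\hat x$, bound the diagonal blocks.

Lemma \ref{lem:kernel} now completes the proof. \qed

\subsection{Optimality of the range}

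\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) Fix $x_0\ne0$, and let $U_\epsilon f=f((\cdot-x_0)/\epsilon)$ and $W_\epsilon=U_\epsilon^{-1}W_-U_\epsilon$. Let $f\in\F$ be such that $\hat f$ vanishes near the ray $\R_+x_0$. Choose $\delta$ so small that $\hat x_0\cdot\hat\xi<1-4\delta$ on $\operatorname{supp}\hat f$.

On $\{\hat x\cdot\hat\xi\le1-3\delta\}$, Lemma \ref{lem:IK} and \eqref{far} give
\[
G-e^{i|x||\xi|}v=e^{ix\cdot\xi}m_-+O(\tau^{-1}),\qquad\tau\ge1 .
\]
Insert this in Theorem \ref{thm:rep}, at the point $x_0+\epsilon y$ and the frequency $\xi/\epsilon$. We find that $W_\epsilon f\to m_-(x_0,D)f$ locally uniformly. Such $f$ are dense in $L^2$, and each $W_\epsilon$ is an isometry. So $W_\epsilon\to m_-(x_0,D)$ weakly on $L^2$.

Suppose that $W_-$ is bounded on $L^1$ or on $L^\infty$. Then the $W_\epsilon$ have the same bound, and so does their limit. Hence $m_-(x_0,\cdot)$ is the Fourier transform of a finite measure, and is continuous at $0$. It is homogeneous of degree zero, so it is constant, and the constant is $m_-(x_0,-x_0)=1$. As $x_0$ is arbitrary, $m_-\equiv1$. Now \eqref{transport} gives $A\equiv0$.

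(2) By \eqref{polar} and the one-dimensional Hardy inequality, $q(u)\ge\nu_0^2\|u/r\|^2$. Boundedness for $p<n/(\frac{n-2}2-\nu_0)$ therefore follows from Proposition \ref{prop:ex}(1) and Theorem \ref{thm:main}.

For the converse, let $\psi_0$ be a lowest eigenfunction of $P$. The subspace $L^2(r^{n-1}dr)\psi_0$ reduces $H$, and the Hankel transform of order $\nu_0$ diagonalizes $H$ on it. Since $W_-$ is unitary, there is $f\in\F$ such that $W_-f$ has a nonzero component in this subspace. By the intertwining property, the component has the form
\[
\psi_0(\hat x)\int_0^\infty(r\lambda)^{-\frac{n-2}2}J_{\nu_0}(r\lambda)\,h(\lambda)\,\lambda^{n-1}d\lambda,
\]
with $h\ne0$ compactly supported in $(0,\infty)$. Replacing $f$ by $F(|D|)f$, with $F$ smooth, replaces $h$ by $Fh$. So we may assume that $\int\lambda^{\nu_0+n/2}h\,d\lambda\ne0$. The integral above is then asymptotic to $c\,r^{\nu_0-\frac{n-2}2}$ as $r\to0$, with $c\ne0$. Hence $W_-f\notin L^p$ for $p\ge n/(\frac{n-2}2-\nu_0)$.
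\end{proof}

\appendix
\section{About the regularity condition and the gauge}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
(1) We have $\|\nabla u\|^2\le2q(u)+C\|u/r\|^2\le C'q(u)$, so $H$ is regular. Let $u=H^{-1}g$ and $\phi=(r+\epsilon)^{-\gamma}$, where $0\le\gamma<\nu_0$. Since $|\nabla\phi|\le\gamma\phi/r$,
\[
\Re\int g\,\phi^2\bar u=q(\phi u)-\|u\nabla\phi\|^2\ge(\nu_0^2-\gamma^2)\|\phi u/r\|^2 .
\]
Apply the Cauchy--Schwarz inequality and let $\epsilon\to0$ to get \eqref{index}. If $V\ge0$, the diamagnetic and Hardy inequalities allow $\nu_0=\frac{n-2}2$.

(2) Let $0\le\gamma<\nu_1<\frac{n-2}2$. Choose a real $V_1\in C_c^\infty(\R^n\setminus0)$ with
\[
r^2(V+V_1)\ge\nu_1^2-\tfrac{(n-2)^2}4 .
\]
Then $H_1=H+V_1$ satisfies the hypothesis of (1) with $\nu_0=\nu_1$. Write $H^{-1}g=u_1+u_2$, where $u_1=H_1^{-1}g$ and $u_2=H^{-1}V_1u_1$. Part (1) bounds $\|r^{-1-\gamma}u_1\|$ by $C\|r^{1-\gamma}g\|$. Powers of $r$ are comparable on $\operatorname{supp}V_1$, so $\|u_2/r\|$ has the same bound. Finally $u_2=H_1^{-1}V_1(u_1+u_2)$, and (1) bounds $\|r^{-1-\gamma}u_2\|$ as well. Thus $\nu\ge\frac{n-2}2$.
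\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:short}]
By Hardy's inequality and Rellich's theorem, $H-H_0:\dot H^1\to\dot H^{-1}$ is compact. Since $H$ is injective on $\dot H^1$, it is invertible. The lower bound for $q$ holds because $A$ and $V$ are bounded.

Put $\varphi(x)=-\int_1^\infty x\cdot A(tx)\,dt$. Then $|\partial^\alpha\varphi|\le C_\alpha r^{-|\alpha|}\langle x\rangle^{-\epsilon}$ and $x\cdot\nabla\varphi=x\cdot A$. So $A_1=A-\nabla\varphi$ satisfies \eqref{hyp}. Multiplication by $e^{i\varphi}$ is an isomorphism of $H^1$ and of $\dot H^1$. Hence
\[
H_1=e^{-i\varphi}He^{i\varphi}=(D-A_1)^2+V
\]
is regular, and it has $p_*=\infty$ by Proposition \ref{prop:ex}(2). Since $\varphi\to0$ at infinity, $W_\pm(H)=e^{i\varphi}W_\pm(H_1)$. If $dA\not\equiv0$, then $A_1\not\equiv0$. Theorems \ref{thm:main} and \ref{thm:sharp}(1) give the result.
\end{proof}

\end{document}
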